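\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Oc}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\nr}[1]{\lVert #1\rVert}
\newcommand{\stepp}{\smallskip\noindent$\bullet$\quad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Helmholtz equation in polyhedral domains]{Resolvent estimate and semiclassical measure for the Helmholtz equation in a polyhedral domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

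\begin{abstract}
We consider the high frequency Helmholtz equation inside or outside a polyhedron of $\R^n$, in any dimension. We prove the non-trapping resolvent estimate as soon as the geometric rays escape or are damped. Nothing is assumed about diffracted rays, convexity, or the relative position of the edges. This extends to polyhedra the real-axis estimate of Baskin and Wunsch for polygons and the stabilization theorem of Bardos, Lebeau and Rauch. We deduce that the energy radiated by a concentrated source is transported by the billiard flow.
\end{abstract}

\maketitle

\section{Statement of the results}

Let $\Omega\subset\R^n$, $n\ge2$, be the interior or the exterior of a polyhedron. We are interested in the limit $h\to0$ for the equation
\begin{equation}\label{helm}
(-h^2\Delta-iha(x)-1)u_h=S_h\quad\text{in }\Omega,
\end{equation}
with the Dirichlet or the Neumann condition. The absorption index $a\ge0$ is continuous and compactly supported, and it may vanish identically. When $\Omega$ is unbounded, $u_h$ is required to be outgoing.

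In a smooth medium, the energy of $u_h$ follows the rays of geometric optics. This was studied for a point source in \cite{BCKP,Bony}, and by Royer \cite{Royer} for a source carried by a possibly unbounded submanifold. These results rest on a resolvent estimate of size $h^{-1}$, valid when each ray escapes or is damped (see \cite{Burq,Royer10}, and \cite{BLR} for bounded smooth domains). Our aim is to obtain both the estimate and the limit in the presence of edges and corners.

The difficulty is diffraction. A ray which hits an edge produces a whole cone of rays, and these do carry singularities \cite{CT,Lebeau,Vasy}. Some of them travel from edge to edge forever, so even the exterior of a cube is trapping for the wave front set. Diffracted waves are weaker than the incident wave if the latter does not focus on the edge \cite{MW,MVW}, but for a focusing wave they have full strength. A resolvent estimate has to hold for all waves.

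For polygons with no three collinear vertices, Baskin and Wunsch \cite{BW} proved that only the geometric rays matter, and obtained a logarithmic resonance-free region. Duyckaerts \cite{Duy} had treated potentials with several inverse square poles. In both cases the singular points are isolated. When $n\ge3$, the rays joining two edges come in continuous families, some rays run along edges into corners, and the cross-section of a corner is itself singular. To our knowledge the estimate was then only available when a multiplier applies, for instance for star-shaped obstacles \cite{CWM} (see \cite{CWSGS} for other obstacles, with a loss). Semiclassical measures on polyhedra are used in \cite{CGM}, but there the edges lie in the observation region. See also \cite{QD} for the Schr\"odinger equation.

\medskip

We now give the definitions. An open set $\Omega$ is \emph{polyhedral} if it is the interior of its closure and $\partial\Omega$ lies in finitely many hyperplanes. Near $x\in\overline\Omega$ it coincides with $x+\Omega_x$, where $\Omega_x$ is a polyhedral cone. We write
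\[
\Omega_x=L_x\times C_x,\qquad N_x=\{\omega\in C_x:|\omega|=1\},
\]
where $L_x$ is the largest vector space of translations preserving $\Omega_x$, and $C_x\subset L_x^\perp$. The \emph{face} of $x$ is $F=\{x'\in x+L_x:\Omega_{x'}=\Omega_x\}$. It is open in $x+L_x$, and we also use the notation $L_F,C_F,N_F$. The faces form a finite partition of $\overline\Omega$, and $\Omega$ is one of them. Those of codimension 1 are the facets. The union of those of codimension at least 2 is denoted by $\Sigma$.

A \emph{ray} is a continuous, piecewise affine path $\gamma$ in $\overline\Omega$, with constant non-zero speed, such that at each interior time $t$ the left and right velocities have the same projection $\zeta$ on $L_{\gamma(t)}$. We say that $t$ is a \emph{collision} if they do not belong to $L_{\gamma(t)}$. They are then of the form
\[
\gamma'(t-)=\zeta-\rho\omega,\qquad\gamma'(t+)=\zeta+\rho\omega',\qquad\rho>0,\quad\omega,\omega'\in\overline{N_{\gamma(t)}}.
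\]
The ray is \emph{geometric} if $\omega'$ is linked to $\omega$ at each collision. This relation is defined by induction on the dimension $m$ of $C=C_{\gamma(t)}$.
\begin{itemize}
\item If $m=1$, then $C$ is a half-line and its unit vector is linked to itself.
\item If $m\ge2$, then $\omega'$ is \emph{linked} to $\omega$ if there is a sequence of geometric rays of $C$, avoiding the origin, whose initial points tend to $\omega$, whose final points tend to $\omega'$, and whose lengths tend to 2.
\end{itemize}
This relation is closed. For $m=1$ it is the law of reflection, and for $m=2$ it is the notion used in \cite{BW}. Iterating on the codimension in this way was suggested in \cite[\S1.1]{MVW}. A ray has only finitely many geometric continuations at a collision (Lemma \ref{classical}).

Our assumption is the following:
\begin{equation}\label{hyp}
\begin{gathered}
\text{for each $R>0$, the geometric rays contained in}\\
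\{x\in\overline\Omega:|x|\le R,\ a(x)=0\}\text{ have bounded length.}
\end{gathered}
\end{equation}

\begin{theorem}\label{th1}
Let $\Omega\subset\R^n$ be a polyhedral open set with compact boundary, and assume \eqref{hyp}. For any $R>0$ there exist $c,h_0>0$ such that for $h\le h_0$ and $S_h\in L^2(\Omega)$ supported in $B(0,R)$, the equation \eqref{helm} has a unique (outgoing) solution, and
\[
\nr{u_h}_{L^2(\Omega\cap B(0,R))}\le\frac ch\,\nr{S_h}_{L^2(\Omega)}.
\]
\end{theorem}

For a bounded connected $\Omega$ with the Dirichlet condition, the Gearhart--Pr\"uss--Huang theorem turns this into the exponential decay of the energy for $\partial_t^2-\Delta+a\partial_t$. Assumption \eqref{hyp} cannot be dropped for the rays which avoid $\Sigma$, as the usual wave packet construction shows. As in \cite{BW}, a geometric ray which meets $\Sigma$ several times need not be a limit of such rays, and we do not claim that the assumption is necessary for it.

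\begin{example}
Let $a=0$ and let $\Omega$ be the exterior of two disjoint convex polytopes $O_1,O_2$. Assume that the shortest vector $e$ of $O_2-O_1$ is not normal to any facet of $O_1$. Then \eqref{hyp} holds. Indeed, a ray reflected by a facet of a convex body leaves this body. So, by induction on $m$, each collision of a geometric ray is either no deflection or one reflection in a facet, and the reflections alternate between $O_1$ and $O_2$. By convexity the ray minimizes the length among such alternating paths with the same ends. With $k$ reflections, its length in $B(0,R)$ is thus at most $k|e|+O(1)$. But for some fixed $\e>0$, one of any two segments joining the bodies and adjacent at $O_1$ is longer than $|e|+\e$. Hence $k$ is bounded.
\end{example}

We turn to the semiclassical measure, for $\Omega$ unbounded and $a=0$. We take the source of \cite{Royer},
\begin{equation}\label{source}
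S_h(x)=h^{\frac{1-n-d}2}\int_\Gamma A(z)\,S\Big(\frac{x-z}h\Big)\,d\sigma_\Gamma(z),
\end{equation}
where $\Gamma\subset\R^n$ is a submanifold of dimension $d<n$, $S$ is a Schwartz function, and the support of $A\in C^\infty(\Gamma)$ is closed in $\R^n$ and contained in $\Omega$. We keep the two conditions at infinity of that paper. First, for some $\sigma_1<1$, the unit normal vectors $(z,\xi)$ of $\Gamma$ satisfy $z\cdot\xi>-\sigma_1|z|$ when $|z|$ is large. Second, for some $\delta>\frac12$ the measure $\langle z\rangle^\delta(|A|+|dA|+|A|\,|\mathrm{II}|)\,d\sigma_\Gamma$ is finite and has mass $O(r^d)$ on balls of radius $r\le1$. Here $\mathrm{II}$ is the second fundamental form.

The reflections in the facets generate a countable group $\mathcal G$, which acts on $\R^{2n}$. Let $\Gamma^\perp$ be the unit normal bundle. We assume that for almost every $(z,\xi)\in\Gamma^\perp$,
\begin{equation}\label{return}
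\forall g\in\mathcal G,\ \forall t>0,\qquad g(z+t\xi,\xi)\notin\Gamma^\perp\cup(\Sigma\times\R^n).
\end{equation}
This always holds when $\Gamma$ is a point or an affine subspace of dimension $d\le n-2$, because $(z,\xi,t)\mapsto z+t\xi$ is then a diffeomorphism onto $\R^n\setminus\Gamma$. We endow $\Gamma^\perp$ with the measure
\[
d\beta=\tfrac\pi2(2\pi)^{d-n}|A(z)|^2|\hat S(\xi)|^2\,d\sigma_\Gamma(z)\,d\xi .
\]

\begin{theorem}\label{th2}
Under these assumptions and those of Theorem \ref{th1}, the solution of \eqref{helm} with the source \eqref{source} satisfies
\begin{equation}\label{formula}
\langle\Op_h^w(q)u_h,u_h\rangle\xrightarrow[h\to0]{}\int_0^\infty\!\!\int_{\Gamma^\perp}q(\phi^t(z,\xi))\,d\beta(z,\xi)\,dt
\end{equation}
for all $q\in C_0^\infty(\Omega\times\R^n)$, where $\phi^t$ is the billiard flow with speed 1.
\end{theorem}

For $\Omega=\R^n$ this is Theorem 1.1 of \cite{Royer} with zero potentials, and we will use that case.

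If Theorem \ref{th1} fails, there is a quasimode which lives in a compact undamped set, and we have to find long geometric rays in this set. The proof has two parts. We first show that a wave crosses a face geometrically if its direction of incidence is a function of the variables which are conserved at the collision. This is done by induction on the codimension, using an exact identity for the Schr\"odinger group of a cone. We then show that a quasimode has a part which satisfies this condition at all its collisions. For this we count the converging directions in a family of rays. This number never increases, even under diffraction, and it drops when the family focuses on a face.

Section \ref{sec-face} deals with waves which travel inside a face, and Section \ref{sec-coll} with collisions. In Section \ref{sec-focus} we control the focusing and prove the two theorems. Appendix \ref{app} collects what we use about ultralimits and semialgebraic sets.

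\section{Propagation along a face}\label{sec-face}

In this section and the next one, $\Omega$ is any polyhedral open set. We set $P=-h^2\Delta$, with form domain $H^1_0(\Omega)$ or $H^1(\Omega)$, and $U(t)=e^{-itP/2h}$. The same boundary condition is used on all the cones and cross-sections below.

We fix a sequence $h\to0$ and take limits along an ultrafilter. Bounded sequences in $L^2(\Omega)$, modulo those which tend to 0, form a Hilbert space $\Hc(\Omega)$. Extension by zero embeds it in $\Hc(\R^n)$, where the Weyl quantization defines a projection-valued measure $E$ on $\R^{2n}$ (see Appendix \ref{app}). The semiclassical measure of $v$ is $\mu_v(B)=\nr{E(B)v}^2$. We say that $v$
\begin{itemize}
\item is \emph{carried} by a Borel set $B\subset\R^{2n}$ if $E(B)v=v$;
\item is \emph{located} in a compact set $J\subset\R^n$ if $\chi v=v$ for all $\chi\in C_0^\infty$ equal to 1 near $J$;
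\item has \emph{frequency} in a compact set $I\subset[0,\infty)$ if $\varphi(\sqrt P)v=v$ for all even $\varphi\in C_0^\infty(\R)$ equal to 1 near $I$.
\end{itemize}

Two standard facts are valid on any open set. The first is that for even $\varphi\in C_0^\infty(\R)$ and a bounded Lipschitz function $g$,
\begin{equation}\label{comm}
\nr{[\varphi(\sqrt P),g]}\le c_\varphi\,h\,\nr{\nabla g}_\infty .
\end{equation}
This follows from the resolvent identity for forms and the Helffer--Sj\"ostrand formula, and it also holds on open subsets of the sphere. The second is \emph{finite speed of propagation}. If $v$ is located in $J$ with frequency at most $\lambda$, then $U(t)v$ is located in $J+\overline B(0,\lambda|t|)$ and only depends on $\Omega$ near this set. To see this, write $U(t)\varphi(\sqrt P)$ as a superposition of the operators $\cos(s\sqrt{-\Delta})$, as in \cite{CGT}, and use non-stationary phase. For $t=0$ the same argument shows that $\varphi(\sqrt P)v$ only depends on $\Omega$ near $J$.

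\medskip

Let $C\subset\R^m_y$ be a polyhedral cone, $N=C\cap\mathbb S^{m-1}$ and $r=|y|$. We identify $L^2(C)$ with $L^2(\R_+,dr)\otimes L^2(N)$. Then
\[
P_C=h^2\Big(-\partial_r^2+\frac{\nu^2-1/4}{r^2}\Big),\qquad\nu=\sqrt{-\Delta_N+(m-2)^2/4},
\]
and $\nu$ has compact resolvent. For the half-line we take $\nu=\frac12$ (Dirichlet) or $\nu=-\frac12$ (Neumann). Given $t>0$, let $M=e^{ir^2/2ht}$ and let $\Fc_t$ be the Hankel transform with kernel $(ht)^{-1}\sqrt{rr'}J_\nu(rr'/ht)$. It is a unitary involution which exchanges $r$ and $t\sqrt{P_C}$. The functional calculus on cones \cite{CT} and Weber's integral give
\begin{equation}\label{hankel}
U_C(t)=-i\,e^{-i\pi\nu/2}M\Fc_tM .
\end{equation}
Comparing this formula with its adjoint, we obtain the identity on which Section \ref{sec-coll} is based:
\begin{equation}\label{lens}
U_C(t)=-e^{-i\pi\nu}M^2\,U_C(-t)\,M^2 .
\end{equation}

Let $G$ be $C$ or $N$. A bounded sequence of $L^2$ functions on $G$, with values in a Hilbert space, is called \emph{slow} if its frequency is 0. Equivalently, it has a representative in the form domain such that $h\nabla v\to0$. The next lemma allows us to forget the boundary for such sequences.

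\begin{lemma}\label{slow}
The extension by zero of a slow sequence on $G$ is slow on the ambient space $\R^m$ or $\mathbb S^{m-1}$. The restriction to $G$ of a slow sequence on the ambient space is slow.
\end{lemma}

\begin{proof}
The hyperplanes which contain $\partial C$ cut the ambient space into finitely many Lipschitz cells. Let $\varrho$ be the distance to these hyperplanes. On each cell the trace inequality gives
\[
\int_{\varrho<h}|v|^2\le c\,\nr v\,\big(\nr{h\nabla v}+h\nr v\big)\to0 .
\]
So $\tilde v=\min(1,\varrho/h)v$ represents the same vector, and $h\nabla\tilde v\to0$. It belongs to $H^1_0$ of each cell, so it can be restricted or extended by zero.
\end{proof}

\begin{lemma}\label{point}
Let $v\in\Hc(\R^k_z\times C)$ be located in a compact subset of $\{y=0\}$, with frequency in $I$ with respect to $P_C$. For $t>0$, $U_C(t)v$ is located in $\{|y|\in tI\}$ and $M^{-1}U_C(t)v$ is slow in $y$.
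\end{lemma}

\begin{proof}
For any $\delta>0$ we have $Mv=e^{i\min(r,\delta)^2/2ht}v$. Applying \eqref{comm} and letting $\delta\to0$, we see that $Mv$ has frequency in $I$. It is also located in $\{y=0\}$. We conclude with \eqref{hankel}, since $\nu$ commutes with $r$ and $P_C$.
\end{proof}

The phase space of the rays between their collisions is
\[
X=\{(x,\xi):x\in\overline\Omega,\ \xi\in L_x\}=\bigsqcup_F F\times L_F .
\]

\begin{proposition}\label{flight}
\begin{enumerate}[(i)]
\item If $B\subset X$ is a Borel set, then $E(B)$ preserves $\Hc(\Omega)$.
\item Let $v\in\Hc(\Omega)$ be carried by a compact set $K\subset F\times L_F$. Then its frequency is at most $\max_K|\xi|$. If $t\in\R$ and $x+s\xi\in F$ for all $(x,\xi)\in K$ and $s$ between $0$ and $t$, then $U(t)v$ is carried by $\{(x+t\xi,\xi):(x,\xi)\in K\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Near a compact subset of $F$, $\Omega$ coincides with the model $L_F\times C_F$, with variables $(z,y)$. A vector is carried by $K$ if and only if it is concentrated at $y=0$, slow in $y$, and microlocalized in $K$ with respect to $(z,hD_z)$. By Lemma \ref{slow}, multiplication by $1_\Omega=1_{C_F}(y)$ preserves these properties. Hence it commutes with $E(K)$, and (i) follows by inner regularity.

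In the model we have $P=-h^2\Delta_z+P_C$, which gives the bound on the frequency, and $U=U_L\otimes U_C$. The group $U_C$ preserves slowness, and it keeps a slow vector at $y=0$ by finite speed of propagation. Egorov's theorem applies to $U_L$. This proves (ii) in the model. We transfer the result to $\Omega$ by finite speed of propagation, in small time steps.
\end{proof}

We will often use the following consequence of (i). If $v\in\Hc(\Omega)$ is carried by a countable union of Borel sets $B_i\subset X$, then it is an orthogonal sum of vectors of $\Hc(\Omega)$, each carried by a compact subset of one $B_i$.

We call $u\in\Hc(\Omega)$ a \emph{quasimode} if it is located in a compact set and has a representative with $(P-1)u=o(h)$. Then $u$ has frequency 1 and $U(t)u=e^{-it/2h}u$. Therefore
\begin{equation}\label{pair}
|\langle u,U(t)v\rangle|=|\langle u,v\rangle|\qquad\text{for all }v\in\Hc(\Omega),\ t\in\R .
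\end{equation}

\begin{proposition}\label{carried}
A quasimode is carried by $X\cap\{|\xi|=1\}$.
\end{proposition}

\begin{proof}
The vector $u$ is an orthogonal sum of vectors $v=1_Ju$, where $J$ is a compact subset of a face $F$ and $1_J$ is the projection on the vectors located in $J$. By \eqref{comm}, $v$ has frequency 1. We work in the model $L_F\times C_F$. Let $\varphi\in C_0^\infty((0,\infty))$ be real and $v'=\varphi(\sqrt{P_C})^2v$. This vector is located in $J$. For small $t>0$, Lemma \ref{point} shows that $U(t)v'$ is located in $\{|y|\in t\supp\varphi\}$. The mass of $u$ in this set tends to 0 with $t$, since the sets $\{0<|y|\le\e\}$ decrease to the empty set. By \eqref{pair},
\[
\nr{\varphi(\sqrt{P_C})v}^2=\langle u,v'\rangle=0 .
\]
As its frequency is bounded, $v$ is slow in $y$, and then $|hD_z|=1$ on $v$. By Lemma \ref{slow}, $v$ is carried by $\{(x,\xi)\in J\times L_F:|\xi|=1\}$.
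\end{proof}

\section{Propagation through edges and corners}\label{sec-coll}

We begin with two classical properties. The first one is a version of Sinai's bound for billiards in a polyhedral angle \cite{Sinai}.

\begin{lemma}\label{classical}
Let $C\subset\R^m$ be a polyhedral cone.
\begin{enumerate}[(i)]
\item The rays of $C$ satisfy $|\gamma(t)|=|\gamma(0)+t\gamma'(0)|$, and their number of collisions is bounded.
\item There is a finite set $\mathcal G_C\subset O(m)$ such that any geometric ray satisfies $\gamma(t)=g(\gamma(0)+t\gamma'(0))$, with $g\in\mathcal G_C$ constant between collisions.
\end{enumerate}
\end{lemma}

\begin{proof}
\stepp In a cone we have $x\in L_x$, so $\gamma\cdot\gamma'$ is continuous. This gives the formula for $|\gamma|$. We bound the collisions by induction on $m$. If $C$ is invariant along a line, we project along this line. Otherwise, a ray through the origin is radial and has one collision at most. For any other ray, the curve $\gamma/|\gamma|$ has the same length as for a straight line, hence at most $\pi$. We can thus cut $\gamma$ into a bounded number of pieces, each lying in a conic neighborhood of some $\omega\in\overline N$ where $C$ coincides with its tangent cone at $\omega$. This tangent cone is invariant along $\R\omega$, and we are back to the first case.

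\stepp By (i), it is enough to prove that linked directions satisfy $\omega'=-g\omega$, with $g$ in a finite set of orthogonal maps depending only on the cone. This is clear in dimension 1. If it holds in dimensions less than $m$, then (ii) holds for the rays of $C$ which avoid the origin. Take a sequence of such rays, with speed 1, as in the definition of linked directions. The formula for $|\gamma|$ shows that $\gamma'(0)\to-\omega$. Hence $\omega'=g(\omega-2\omega)$ for one of finitely many $g$.
\end{proof}

For $w=(x,\xi)\in X$, let $\tau(w)\in(0,\infty]$ be the first positive time at which $x+t\xi$ leaves the face of $x$. If it is finite we set $x_*=x+\tau\xi$ and write $\xi=\zeta-\rho\omega$ with $\zeta\in L_{x_*}$, $\rho>0$ and $\omega\in\overline{N_{x_*}}$. The quantities which do not involve the direction of incidence $\omega$ are
\[
\kappa(w)=(\tau,x_*,\zeta,\rho).
\]

A compact set $K\subset F\times L_F$ is called \emph{elementary}, with exit time $t$, if there are a face $F'$, a point $x_0\in F'$, $\delta>0$ and $t_0\ge0$ such that $\Omega$ coincides with $x_0+\Omega_{x_0}$ in $B(x_0,4\delta)$, and on $K$
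\[
x_*\in F'\cap B(x_0,\delta),\qquad t_0<\tau<t,\qquad(t-t_0)|\xi|<\delta .
\]
For any $T\le\infty$, the set $\{\tau<T\}$ is a countable union of Borel sets whose compact subsets are elementary with exit time less than $T$. The diffracted image of an elementary set is
\[
D(K)=\big\{(x_*+(t-\tau)\xi',\xi'):w\in K,\ \xi'=\zeta+\rho\omega',\ \omega'\in\overline{N_{F'}}\big\}.
\]
Its geometric image $G(K)$ is the subset for which $\omega'$ is linked to $\omega$. Both are compact subsets of $X$.

\begin{proposition}\label{collision}
Let $v\in\Hc(\Omega)$ be carried by an elementary set $K$ with exit time $t$.
\begin{enumerate}[(i)]
\item $U(t)v$ is carried by $D(K)$.
\item If $\kappa$ is injective on $K$, then $U(t)v$ is carried by $G(K)$.
\end{enumerate}
\end{proposition}

The second statement relies on the following estimate, in which there is no semiclassical parameter.

\begin{lemma}\label{link}
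Let $C=C_{F'}$ have dimension $m\ge2$ and let $\omega_0\in\overline N$. If no point in the support of $b\in C^\infty(\mathbb S^{m-1})$ is linked to $\omega_0$, then
\[
\nr{b\,e^{-i\pi\nu}1_{B(\omega_0,\delta)}}_{\mathcal L(L^2(N))}\xrightarrow[\delta\to0]{}0 .
\]
\end{lemma}

We prove the two results together, for all polyhedral sets and all sequences $h\to0$, by induction on $m=\operatorname{codim}F'$. The proposition for $m$ uses the lemma for $m$ (and nothing if $m=1$). The lemma for $m$ uses the proposition in codimensions less than $m$.

\begin{proof}[Proof of Proposition \ref{collision}]
\stepp By Proposition \ref{flight} and finite speed of propagation we can assume that $t_0=0$ and $\Omega=L\times C$. The points of $K$ are of the form $(z,r\omega;\zeta,-\rho\omega)$ with $r=\rho\tau$. By \eqref{lens},
\[
U(t)v=-e^{-i\pi\nu}v_1,\qquad v_1=U_L(t)M^2U_C(-t)M^2v .
\]
The first factor $M^2$ changes the radial momentum into $2r/t-\rho$. Along the backward flow, the radius then varies linearly from $r$ to $\rho(t-\tau)>0$. \emph{There is no collision along this path}, so Proposition \ref{flight} applies to $U_C(-t)=U_L(t)U(-t)$. The second factor $M^2$ changes the radial momentum into $\rho$. Thus $v_1$ is carried by
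\[
K_1=\big\{(z+t\zeta,\rho(t-\tau)\omega;\zeta,\rho\omega):w\in K\big\}.
\]

We use polar coordinates in $y$, and denote by $\sigma$ the variables $(z,r)$ together with their duals. On $K_1$, knowing $\sigma$ is equivalent to knowing $\kappa(w)$, and the angular momentum vanishes. So $v_1$ is microlocalized in $\sigma(K_1)$ with respect to $\sigma$, and it is slow on $N$ by Lemma \ref{slow}. Both properties are preserved by $e^{-i\pi\nu}$. By Lemma \ref{slow} again, they imply that $e^{-i\pi\nu}v_1$ is carried by $D(K)$. This proves (i), and also (ii) if $m=1$.

\stepp Assume that $m\ge2$ and $\kappa$ is injective. Then $\omega$ is a continuous function of $\sigma$ on $K_1$. Let $\sigma_0\in\sigma(K_1)$ and let $\omega'\in\overline N$ be a direction which is not linked to $\omega(\sigma_0)$. As the relation is closed, we can find a smooth $b$ with $b(\omega')=1$ and a compact neighborhood $J$ of $\omega(\sigma_0)$ in $\overline N$ such that no point of $\supp b$ is linked to a point of $J$. Let $q(\sigma)$ be a real test function such that $q(\sigma_0)=1$ and $\omega(\sigma)\in J$ on $\supp q\cap\sigma(K_1)$.

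Let $\e>0$. By Lemma \ref{link} and compactness, there is $\delta>0$ such that $\nr{be^{-i\pi\nu}1_{B(\omega,\delta)}}\le\e$ for all $\omega\in J$. We write $q^2=\sum_iq_i^2$, where $\omega(\sigma)$ varies by less than $\delta/2$ on the support of each $q_i$. The quantizations $Q,Q_i$ of these symbols act in $(z,r)$, so they commute with $b$ and $\nu$. In $\Hc$ we get
\[
\nr{bQe^{-i\pi\nu}v_1}^2=\sum_i\nr{be^{-i\pi\nu}Q_iv_1}^2\le\e^2\sum_i\nr{Q_iv_1}^2=\e^2\nr{Qv_1}^2 .
\]
The left-hand side is therefore zero, and the measure of $U(t)v$ vanishes near $(\sigma_0,\omega')$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{link}]
\stepp We first consider a single scale. Let $g\in\Hc(N)$ be located at $\omega_0$ and spectrally supported in $\frac14\le h\nu\le4$. We claim that
\begin{equation}\label{single}
b\,e^{-i\pi\nu}g=0 .
\end{equation}
We work in $\Omega=C$. Let $f\in C_0^\infty(\R)$ have norm 1 in $L^2$, fix $t>0$, and set
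\[
v=h^{-1/4}f\Big(\frac{r-1}{\sqrt h}\Big)\otimes g,\qquad v'=M^{-2}v .
\]
These vectors are located at the point $\omega_0$. We have $(P-h^2\nu^2)v\to0$ and $(P-4t^{-2}-h^2\nu^2)v'\to0$. Since $\nu$ commutes with $P$, the vector $e^{-i\pi\nu}v$ has frequency at most 4, and $v'$ has frequency in $I=[2/t,2/t+4]$. Moreover \eqref{lens} gives
\begin{equation}\label{back}
U(-t)e^{-i\pi\nu}v=-M^{-2}U(t)v' .
\end{equation}

\stepp Consider the geometric rays with $\gamma(0)=\omega_0$, $|\gamma'(0)|\in I$ and $\gamma'(0)\notin\R\omega_0$. By Lemma \ref{classical} they avoid the origin, so their collisions are on faces of codimension less than $m$. Let $B_s\subset X$ be the set of the points $(\gamma(s),\gamma'(s))$ for which $s$ is not a collision, and let $J_t$ be the closure of the set of the points $\gamma(t)$. We show that $U(t)v'$ is located in $J_t$.

We apply Lemma \ref{point} with $k=0$ to the whole tangent cone of $C$ at $\omega_0$. With Lemma \ref{slow}, it shows that for small $s>0$ the vector $U(s)v'$ is carried by the points $(\omega_0+s\xi,\xi)\in X$ with $|\xi|\in I$. Its component on $\{\xi\in\R\omega_0\}$ is slow on $N$. This component is then orthogonal to $U(s)v'$, on which $h\nu\ge\frac14$, so it vanishes. Hence $U(s)v'$ is a sum of vectors carried by compact subsets of $B_s$.

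Now let $s<t$ and let $v''\in\Hc(C)$ be carried by any compact subset of $B_s$. The image by $U(t-s)$ of its component on $\{\tau\ge t-s\}$ is located in $J_t$. This follows from Proposition \ref{flight} for times less than $t-s$, and finite speed of propagation. For the other component, Lemma \ref{classical} gives
\[
B_s\subset\bigcup_{g'\in\mathcal G_C}\{(x,\xi):x-s\xi=g'\omega_0\}.
\]
On each of these sets $\kappa$ is injective, because $x_*=g'\omega_0+(s+\tau)\xi$. So this component is a sum of vectors carried by elementary sets $K$ on which $\kappa$ is injective, with exit times $t_K<t-s$. By the induction hypothesis, their images by $U(t_K)$ are carried by the compact sets $G(K)\subset B_{s+t_K}$. We repeat the argument for these images. The number of collisions is bounded, so the process stops after a bounded number of steps. Thus $U(t)v'$ is located in $J_t$.

By \eqref{back} and finite speed of propagation, $e^{-i\pi\nu}v$ is located within distance $4t$ of $J_t$. It is also located in $\overline N$, and it does not depend on $t$. The rays which define $J_t$ have lengths in $[2,2+4t]$. Letting $t\to0$, we see that $e^{-i\pi\nu}g$ is located in the set of directions linked to $\omega_0$. This proves \eqref{single}.

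\stepp It remains to sum over the scales. Let $1=\sum_{j\ge0}\varphi_j^2$ be a dyadic partition in $\nu$, with $\varphi_j=\varphi(2^{-j}\nu)$ for $j\ge1$ and $\supp\varphi\subset[\frac12,2]$. Let $\tilde\varphi_j=\tilde\varphi(2^{-j}\nu)$, where $\tilde\varphi$ is supported in $[\frac14,4]$ and equal to 1 on $\supp\varphi$. Let $\theta_\e$ be a smooth cutoff supported in $B(\omega_0,\e)$ and equal to 1 near $\omega_0$. Then
\[
\lim_{\e\to0}\limsup_{j\to\infty}\nr{be^{-i\pi\nu}\tilde\varphi_j\theta_\e}=0 .
\]
Indeed, otherwise we could choose $\e\to0$, $h=2^{-j}$ with $h\nr{\nabla\theta_\e}_\infty\to0$, and unit vectors $f_h$ such that $g=\tilde\varphi_j\theta_\e f_h$ violates \eqref{single}, although it is located at $\omega_0$ by \eqref{comm}.

Given $\eta>0$, fix $\e$ such that the norm above is at most $\eta$ for $j$ large. Let $g$ be supported in $B(\omega_0,\delta)$, with $\delta$ so small that $\theta_\e g=g$. By \eqref{comm},
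\[
\varphi_jbe^{-i\pi\nu}g=be^{-i\pi\nu}\tilde\varphi_j\theta_\e\varphi_jg+O_\e(2^{-j})\nr g .
\]
For $j_0$ large enough, independent of $\delta$, we deduce
\[
\nr{be^{-i\pi\nu}g}\le2\eta\nr g+\sum_{j<j_0}\nr{\varphi_jbe^{-i\pi\nu}g}.
\]
The operators in the last sum have finite rank, so their norms on $L^2(N\cap B(\omega_0,\delta))$ tend to 0 with $\delta$.
\end{proof}

\section{Control of the focusing on the faces}\label{sec-focus}

Let $X_1=\{w\in X:|\xi|=1,\ \tau(w)<\infty\}$. This set and the map $\kappa$ are semialgebraic. For a semialgebraic set $Y\subset X_1$ we consider all the continuations of its rays after the next collision:
\[
Y^+=\big\{(x_*+s\xi',\xi'):w\in Y,\ s>0,\ \xi'=\zeta+\rho\omega',\ \omega'\in\overline{N_{x_*}}\big\}\cap X_1 .
\]
For $Y\ne\emptyset$, let $\ind Y\in\{0,\dots,n\}$ be the largest $j$ for which there is a semialgebraic $C^1$ map from a non-empty open subset of $\R^j$ to $Y$, along which the quadratic form $\delta x\cdot\delta\xi$ is negative definite. This is the number of directions in which rays of $Y$ can converge. The monotonicity of this form is classical for billiards \cite{Woj}, and related convexity properties of rays reflected on linear subspaces appear in \cite{FKM}.

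\begin{lemma}\label{index}
Assume that $Y^+\neq\emptyset$. Then $\ind Y^+\le\ind Y$. If all the non-empty fibers of $\kappa|_Y$ are infinite, then $\ind Y^+<\ind Y$.
\end{lemma}

\begin{proof}
Let $p\in\Oc\subset\R^j\mapsto(x',\xi')\in Y^+$ be a map along which the form is negative definite. After shrinking $\Oc$ we can write $x'=x_*+s\xi'$, where $w\in Y$ and $s>0$ are semialgebraic $C^1$ functions of $p$, $\kappa(w)$ is $C^1$, and $x_*$ stays in one face $F'$. Then $\delta x_*\in L_{F'}$, while $\xi-\zeta$ and $\xi'-\zeta$ are orthogonal to $L_{F'}$. Since $x=x_*-\tau\xi$ and $|\xi|=|\xi'|=1$, we get
\begin{equation}\label{forms}
\delta x\cdot\delta\xi=\delta x_*\cdot\delta\zeta-\tau|\delta\xi|^2,\qquad
\delta x'\cdot\delta\xi'=\delta x_*\cdot\delta\zeta+s|\delta\xi'|^2 .
\end{equation}
So $\delta x_*\cdot\delta\zeta$ is negative definite in $\delta p$, and hence so is $\delta x\cdot\delta\xi$. This gives $\ind Y\ge j$.

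If the fibers are infinite, we can choose instead a family $w(p,\lambda)\in Y$, injective in $\lambda\in(0,1)$, with $\kappa(w(p,\lambda))=\kappa(w(p))$. On a smaller open set it is $C^1$ and $\partial_\lambda\xi\ne0$. The first formula of \eqref{forms} still holds. Its right-hand side is negative if $\delta p\ne0$ because of the first term. If $\delta p=0$ and $\delta\lambda\neq0$, it is negative because of the second. Thus $\ind Y\ge j+1$.
\end{proof}

We can now prove the main property of quasimodes.

\begin{proposition}\label{main}
Let $\Omega$ be a polyhedral open set. If a non-zero quasimode is located in a compact set $Z$, then $Z$ contains geometric rays of arbitrarily large length.
\end{proposition}

\begin{proof}
\stepp Let $u$ be the quasimode and $\mu=\mu_u$. Let $K\subset X$ be compact with $\mu(K)>0$, and set $v=E(K)u$. Then $\langle u,v\rangle=\mu(K)$. By \eqref{pair}, any Borel set which carries $U(t)v$ has positive $\mu$-measure.

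Let $X_Z$ be the set of the $(x,\xi)\in X$ with $|\xi|=1$ such that the connected component of $x$ in $(x+\R\xi)\cap F$ lies in $Z$, where $F$ is the face of $x$. We have $X_Z\subset X_1$. By Proposition \ref{carried}, and the remark above combined with Proposition \ref{flight} for rational times, $u$ is carried by $X_Z$. Similarly, Proposition \ref{collision} shows that if $K$ is elementary and $\mu(K)>0$, then
\begin{equation}\label{positive}
\mu(D(K))>0,\quad\text{and}\quad\mu(G(K))>0\ \text{ if $\kappa$ is injective on $K$.}
\end{equation}
In particular $\mu(Y)>0$ implies $\mu(Y^+)>0$.

\stepp Among the semialgebraic sets $Y\subset X_1$ with $\mu(Y)>0$, call \emph{minimal} those which have the smallest index. If $Y$ is minimal, then so is $Y^+$ by Lemma \ref{index}. The union $Y_\infty$ of the infinite fibers of $\kappa|_Y$ is semialgebraic. It is $\mu$-null, since otherwise $Y_\infty^+$ would have positive measure and index less than $\ind Y$. So, up to a null set, a minimal set is a finite union of semialgebraic sets on which $\kappa$ is injective.

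\stepp Let $B_0$ be the intersection of $X_Z$ with a minimal set. Assume that we have built a Borel set $B_k\subset X_Z$ of positive measure, contained in a minimal set $Y$. It contains an elementary set $K$ of positive measure on which $\kappa$ is injective. We set
\[
B_{k+1}=G(K)\cap X_Z\subset Y^+ .
\]
By \eqref{positive} this set has positive measure, so the construction goes on indefinitely. Any point of $B_k$ is reached by a geometric ray contained in $Z$ with $k$ collisions. Finally, $Z$ is covered by finitely many balls in which $\Omega$ coincides with a cone. By Lemma \ref{classical}, the lengths of these rays tend to infinity with $k$.
\end{proof}

To deduce the theorems we use a standard property of the free outgoing resolvent $R_0=(-h^2\Delta-1-i0)^{-1}$ (see \cite{Burq}). If $f_h$ is bounded in $L^2$ with a fixed compact support, then $hR_0f_h$ is locally bounded. Locally, it is carried by the union of the forward half-lines issued from $\supp\mu_f\cap\{|\xi|=1\}$.

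\begin{proof}[Proof of Theorem \ref{th1}]
We can assume that $B(0,R)$ contains $\partial\Omega$ and $\supp a$. By the Fredholm alternative it is enough to prove the a priori estimate. If it fails, there is a sequence of solutions with $h\to0$, $\nr{u}_{L^2(\Omega\cap B(0,R+2))}=1$ and $S_h=o(h)$.

If $\Omega$ is unbounded, let $\theta$ be smooth, equal to 0 on $B(0,R)$ and to 1 outside $B(0,R+1)$. Then $\theta u=R_0[P,\theta]u$ and $[P,\theta]u=O(h)$. So $u$ is locally bounded, and $x\cdot\xi>0$ on the support of its measure $\mu$ over $\{|x|>R+1\}$. Let $\chi\in C_0^\infty$ be radial, non-increasing and equal to 1 near $\overline B(0,R+1)$. Pairing \eqref{helm} with $\chi u$ and taking the imaginary part gives
\[
\lim\int a|u|^2\,dx=\int\xi\cdot\nabla\chi\,d\mu\le0 .
\]
This also holds when $\Omega$ is bounded, the right-hand side being 0. Since $\chi$ is arbitrary, $\sqrt a\,u\to0$ and $u\to0$ locally in $\{|x|>R+1\}$, and so does $h\nabla u$ there. It follows that $(P-1)(\chi u)=o(h)$. Thus $\chi u$ is a non-zero quasimode located in $\{x\in\overline\Omega:|x|\le R+1,\ a(x)=0\}$. Proposition \ref{main} contradicts \eqref{hyp}.
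\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
\stepp Let $\tilde u=R_0S_h$. By \cite[Theorem 1.1 and Section 2]{Royer}, $\tilde u$ is locally bounded and concentrates on $\{|\xi|=1\}$, and its measure $\tilde\mu$ is given by \eqref{formula} with the free flow. Moreover $\Op^w_h(q)S_h=o(h)$ if $q\in C_0^\infty$ is supported away from the normal vectors to $\Gamma$ over $\supp A$.

Let $\theta\in C^\infty(\R^n)$ vanish near $\R^n\setminus\Omega$, with $1-\theta$ compactly supported at a distance $t_0>0$ from $\supp A$. If $R_\Omega$ is the outgoing resolvent in $\Omega$, we have
\[
u_h=\theta\tilde u+hR_\Omega f,\qquad f=h^{-1}\big((1-\theta)S_h-[P,\theta]\tilde u\big).
\]
Here $(1-\theta)S_h=O(h^\infty)$, and $f$ is bounded with a fixed compact support. By Theorem \ref{th1}, $u_h$ is locally bounded. Let $\mu$ be its measure on $\Omega\times\R^n$, for an arbitrary sequence and ultrafilter.

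Fix a $\sigma$-compact set of full $\beta$-measure, over $\supp A$, on which \eqref{return} holds. Let $\Ac$ be the set of the points $g(z+t\xi,\xi)$ with $(z,\xi)$ in this set, $g\in\mathcal G$ and $t>0$. By \eqref{return}, the number $t$ is determined by the point. We call it the \emph{age}. As long as the age remains positive, the billiard trajectory of a point of $\Ac$ over $\Omega$ stays in $\Ac$, avoids $\Sigma$ and $\Gamma^\perp$, and meets the facets transversally.

\stepp We claim that the measure of $hR_\Omega f$ over $\Omega$ is concentrated on the points of $\Ac$ of age at least $t_0$. This is true for $f$, since $\mu_f\le c|\nabla\theta|^2\tilde\mu$. By Theorem \ref{th1} we can decompose $f$, and assume that it is carried by a compact set $K$ of such points over $\Omega$.

The trajectories issued from $K$ are geometric rays. By \eqref{hyp}, at some time $T$ they are all outgoing and outside a ball containing the obstacle. Set $f_t=e^{it/2h}U(t)f$. By Egorov's theorem and the method of images, $f_t$ is microlocalized on $\phi^t(K)$, uniformly for $t\in[0,T]$. If $\chi\in C_0^\infty$ is equal to 1 on a large ball, we have
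\[
(P-1)\,\frac i2\int_0^T\chi f_t\,dt=h(f-\chi f_T)+o(h).
\]
Moreover $hR_0(\chi f_T)\to0$ near the obstacle. So Theorem \ref{th1} gives, locally in $L^2(\Omega)$,
\[
hR_\Omega f=\frac i2\int_0^T\chi f_t\,dt+hR_0(\chi f_T)+o(1).
\]
The measure of the right-hand side is supported on the forward trajectories of $K$. This proves the claim.

\stepp Hence $\mu$ is concentrated on $\Ac$, and it coincides with $\tilde\mu$ on the points of age less than $t_0$. Near a compact piece of trajectory of positive age, we have $(P-1)u_h=o(h)$ microlocally, and this remains true across a facet after an odd or even reflection. So $\mu$ is invariant under the billiard flow in a tube around this piece. Covering $\Ac$ by countably many tubes, we see that for $s\ge0$ the map $\phi^s$ sends the restriction of $\mu$ to the ages in $(0,t_0)$ onto its restriction to the ages in $(s,s+t_0)$. Thus $\mu$ is the right-hand side of \eqref{formula}. As it depends neither on the sequence nor on the ultrafilter, the theorem follows.
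\end{proof}

\appendix

\section{Short review about ultralimits and semialgebraic sets}\label{app}

Fix a sequence $h\to0$ and a free ultrafilter on its indices. Every bounded sequence of numbers has a limit along the ultrafilter, which is one of its cluster points. The form $\lim\langle u_h,v_h\rangle$ makes $\Hc(\R^n)$ a Hilbert space, on which every bounded family of operators acts. This only serves to avoid repeated extractions of subsequences.

By the symbolic calculus \cite{Zworski}, $q\mapsto\Op_h^w(q)$ induces a $*$-homomorphism from $C_0^\infty(\R^{2n})$ to the operators on $\Hc(\R^n)$, and the image of $q$ has norm at most $\sup|q|$. By the spectral theorem it is of the form $q\mapsto\int q\,dE$ for a regular projection-valued measure $E$. The projection $E(\R^{2n})$ is not the identity, since mass can escape to infinity. For $K$ compact, $v$ is carried by $K$ if and only if $\Op_h^w(q)v=v$ for all test functions $q$ equal to 1 near $K$. The measure $E$ is transported in the usual way by changes of variables, by multiplication by $e^{i\psi/h}$ with $\psi$ real and quadratic, and by the free Schr\"odinger group. The same construction, applied to multiplication operators, gives the projections $1_J$.

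A set is semialgebraic if it is a finite Boolean combination of sets defined by polynomial inequalities, and a map is semialgebraic if its graph is. We have used the following facts, for which we refer to \cite{BCR}.
\begin{enumerate}[(i)]
\item A set defined from semialgebraic sets by a first order formula is semialgebraic. A semialgebraic map on an open set is $C^1$ on a dense open subset.
\item The finite fibers of a semialgebraic map have bounded cardinality. Their union splits into finitely many semialgebraic sets on which the map is injective.
\item Let $W\to\Oc$ be a semialgebraic surjection onto a non-empty open set of $\R^j$. After shrinking $\Oc$, there is a semialgebraic bijection $\Oc\times W_0\to W$ over $\Oc$. In particular there is a section, and if the fibers are infinite then $W_0$ contains an arc.
\end{enumerate}

\end{document}
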